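\documentclass{article}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newcommand{\sus}[1]{\paragraph{#1.}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\uncut}{\operatorname{uncut}}
\newcommand{\mwc}{\textsc{Multiway Cut}}
\newcommand{\bis}{\textsc{Minimum Bisection}}
\newcommand{\unc}{\textsc{Minimum UnCut}}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}
\title{\large\bfseries Root paths, excluded minors, and approximation schemes
for cut problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{rerouting} of a graph is obtained by repeatedly sliding an end of an
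edge along a path. We prove that every $n$-vertex graph from a class with an
excluded minor has a random rerouting of tree-width $O(\epsilon^{-1}\log n)$
that preserves all cuts up to an expected factor $1+\epsilon$. The same holds
for distances, where the dependence on $n$ is best possible.

It follows that the edge-weighted problems \mwc, \bis, and \unc\ have
deterministic polynomial time approximation schemes on every class of graphs
with an excluded minor.
\end{abstract}

\section{Introduction}
Many approximation schemes work by discarding a small part of the input graph
so that the rest has small tree-width. Baker \cite{baker} introduced this method
for planar graphs, and Grohe \cite{grohe} carried it over to all classes with an
excluded minor. His key observation concerns the pieces of the
Robertson--Seymour decomposition. Once a bounded number of vertices is removed
from such a piece, the planar bound on tree-width in terms of radius holds
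again, even across the vortices.

The method does not directly apply to problems that ask for a light cut. The
discarded edges are light compared with the whole graph, but they may be much
heavier than the optimum. Three basic problems illustrate the gap. \mwc\ is
APX-hard in general \cite{dahlhaus}. It has a polynomial time approximation
scheme (PTAS) on planar graphs, due to Bateni, Hajiaghayi, Klein, and Mathieu
\cite{bhkm}. \bis\ has an $O(\log n)$-approximation in general \cite{raecke},
and Fox, Klein, and Mozes \cite{fkm} gave a scheme for planar graphs that
slightly relaxes the balance condition. \unc\ is solvable in polynomial time on
planar graphs \cite{hadlock}, but is NP-hard on graphs without a $K_6$-minor
\cite{barahona}. To our knowledge, it has been open for each of the three
whether there is a PTAS on every class with an excluded minor. We show that
there is (Theorems \ref{t:bis}, \ref{t:unc}, and \ref{t:mwc}). The number of
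terminals in \mwc\ is unrestricted, and the bisections are exactly balanced.

Our main structural result, Theorem \ref{t:main}, moves edges instead of
discarding them. It reduces the tree-width to $O(\epsilon^{-1}\log n)$ while
increasing the sum of weight times length over all edges by a factor of at most
$1+\epsilon$. A single logarithm is what we need, since dynamic programming
then takes polynomial time.

The closest earlier results concern stochastic embeddings with expected
distortion $1+\epsilon$. Cohen-Addad, Le, Pilipczuk, and Pilipczuk \cite{clpp}
embedded graphs with an excluded minor and polynomial aspect ratio into graphs
of polylogarithmic tree-width. For planar graphs the bound was lowered to
$O(\epsilon^{-1}\log^3n)$ by Chang et al.\ \cite{chang}, and very recently to
$O(\epsilon^{-1}\log n)$ by Le \cite{le}. We obtain the last bound for every
excluded minor and every aspect ratio (Theorem \ref{t:emb}). We claim no
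novelty for the planar case or its consequences.

The proof applies Grohe's idea to shortest-path forests with many roots. After
a bounded number of vertices is removed, a forest with $N$ roots contains
$O(\sqrt N)$ paths that form a balanced separator. We choose the roots so that
each of these paths is surrounded by only an $O(1/N)$ fraction of the graph.
Edges can then be slid cheaply to the roots of the paths. Separators made of
shortest paths, and the use of a few portals on a separator, are well
established \cite{ag,agkkw,mp}. The passage from lengths to weights is that of
R\"acke \cite{raecke}; see also \cite{af}. Further sources are named where we
use them.

Section \ref{s:prel} collects notation and known results. Section
\ref{s:paths} treats root paths and balls, and Section \ref{s:minors} contains
the rerouting theorem. The approximation schemes are derived in Section
\ref{s:approx}. Section \ref{s:other} gives two applications to distances.

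\section{Preliminaries}\label{s:prel}
Graphs are finite and loopless, and may have parallel edges. A graph is
\emph{$K_h$-free} if it has no $K_h$-minor. We fix $h$ throughout. Constants in
the $O$-notation and degrees of polynomials may depend on $h$. Logarithms are
to base 2, and $\epsilon$ is a rational with $0<\epsilon\le1$.

Edges carry positive rational \emph{lengths} $\ell$ and \emph{weights} $w$. The
\emph{volume} of $G$ is $\vol(G):=\sum_ew(e)\ell(e)$. Distances refer to
$\ell$, and a \emph{ball} is a set $\{x\mid\dist(c,x)\le r\}$ with $c$ a vertex
and $r\ge0$. The set of edges with exactly one end in $X$ is $\partial X$. A
set $Y$ \emph{halves} $U$ in $G$ if each component of $G\setminus Y$ contains
at most $|U|/2$ elements of $U$.

\sus{Tree-decompositions}
We call the vertex sets of a tree-decomposition its \emph{blocks}. The
\emph{adhesion} is the largest size of an intersection of two adjacent blocks.
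The \emph{torso} of a block $B$ is the simple graph on $B$ obtained from $G[B]$
by turning the intersections with adjacent blocks into cliques. We use the
following standard facts.

\begin{lem}\label{l:facts}
\begin{enumerate}
\item There is a $d=d(h)\ge1$ such that every simple $K_h$-free graph has an
orientation with out-degrees at most $d$ \cite{mader}.
\item For $N$-vertex graphs from a class with an excluded minor,
tree-decompositions of width $O(\sqrt N)$ exist and can be found in polynomial
time \cite{ast}.
\item In a tree-decomposition, every clique lies in a block, and for every
vertex set $U$ some block halves $U$.
\end{enumerate}
\end{lem}

\sus{The structure theorem}
\begin{defn}\label{d:ae}
A simple graph $\Gamma$ is \emph{$\kappa$-almost embeddable} if it is a union
$\Gamma_0\cup\dots\cup\Gamma_\kappa$ of possibly empty subgraphs as follows.
\begin{enumerate}
\item $\Gamma_0$ is embedded in a closed surface of Euler genus at most
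$\kappa$. There are $\kappa$ disjoint closed discs in the surface. The
embedding meets the $i$th disc only in vertices $x^i_1,\dots,x^i_{m_i}$, which
lie on its boundary in this order. We call these the \emph{boundary vertices}.
\item $\Gamma_1,\dots,\Gamma_\kappa$ are pairwise disjoint, and
$V(\Gamma_i)\cap V(\Gamma_0)=\{x^i_1,\dots,x^i_{m_i}\}$.
\item Each $\Gamma_i$ with $i\ge1$ has a path-decomposition
$B^i_1,\dots,B^i_{m_i}$ of width at most $\kappa$ with $x^i_j\in B^i_j$.
\end{enumerate}
\end{defn}

\begin{theo}[Robertson and Seymour \cite{rs}; algorithm in \cite{dhk,gkr}]
\label{t:rs}
There is a $\kappa=\kappa(h)\ge1$ such that every $K_h$-free graph has a
tree-decomposition of adhesion at most $\kappa$ in which each torso becomes
$\kappa$-almost embeddable when at most $\kappa$ vertices are deleted. The
decomposition, the deleted vertices, and the data of Definition \ref{d:ae} can
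be computed in polynomial time.
\end{theo}

From now on $\kappa$ is this constant.

\section{Root paths and balls}\label{s:paths}
A \emph{rooted forest} in a graph is a subforest, not necessarily spanning,
with one root in each component. The \emph{root path} of a vertex of the forest
is the path that leads from it to its root.

In a graph of radius $r$, the root paths of a breadth-first tree have at most
$r+1$ vertices. So the next two propositions extend the linear bounds on local
tree-width of Eppstein \cite{eppstein} and Grohe \cite{grohe}, whose arguments
we adapt. For shortest-path forests in planar graphs, compare the Voronoi
separators of Marx and Pilipczuk \cite{mp}. Both proofs give polynomial time
algorithms.

\begin{prop}\label{p:surface}
Let $\Gamma$ be a simple graph embedded in a closed surface of Euler genus
$g\le\kappa$, and let $F$ be a rooted forest in $\Gamma$ with $N\ge1$ roots.
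Then $\Gamma$ has a tree-decomposition in which the vertices of $F$ in each
block are covered by $O(\sqrt N)$ root paths.
\end{prop}

\begin{proof}
Add vertices and edges to obtain a triangulation. Extend $F$ to a spanning
forest by attaching all other vertices as descendants. A root path of the new
forest meets the old one in a root path. So we may assume that $\Gamma$ is a
triangulation and that $F$ is spanning.

Let $\Gamma^*$ be the graph on the triangles in which two triangles are
adjacent if they share an edge outside $F$. For a vertex $v$, let $\Phi(v)$ be
the set of triangles incident with $v$ or with a descendant of $v$. We show by
induction from the leaves that $\Phi(v)$ is connected in $\Gamma^*$. The
triangles at $v$ are arranged in a cycle. Two consecutive ones are adjacent in
$\Gamma^*$ unless the edge between them belongs to $F$. If this edge leads to a
child $v'$, then both triangles lie in the connected set $\Phi(v')$. At most
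one edge at $v$ leads to a parent, and a cycle with one link missing is still
connected. This proves the claim. It also shows that $\Gamma^*$ is connected,
because the two triangles at an edge of $F$ lie in a common set $\Phi(v)$.

By Euler's formula, $|E(\Gamma^*)|-|V(\Gamma^*)|=N+g-2$. Deleting vertices of
degree one and suppressing vertices of degree two preserves this difference
(here we allow loops). We are left with one vertex, or with a graph of minimum
degree three and hence at most $2(N+g-2)$ vertices. This graph embeds in the
surface, so its tree-width is $O(\sqrt N)$ by Lemma \ref{l:facts}(2). Undoing
the reductions does not raise a tree-width of at least two. Hence $\Gamma^*$
has a tree-decomposition of width $O(\sqrt N)$.

Replace each block $X$ of it by $\{v\mid\Phi(v)\cap X\ne\emptyset\}$. This set
is the union of the root paths of the corners of the triangles in $X$. Each
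vertex $v$ occurs in a connected set of blocks, since $\Phi(v)$ is connected.
The ends of an edge occur together in every block that came from a triangle at
this edge.
\end{proof}

\sus{Almost embeddable graphs}
\begin{prop}\label{p:ae}
The conclusion of Proposition \ref{p:surface} holds for every $\kappa$-almost
embeddable graph $\Gamma$.
\end{prop}

\begin{proof}
As in \cite{grohe}, place a new vertex $z_i$ in the $i$th disc, join it to all
$x^i_j$, and add the missing edges $x^i_jx^i_{j+1}$. Let $\Gamma_0^+$ be the
resulting extension of $\Gamma_0$. We define a rooted forest $F^+$ in
$\Gamma_0^+$. The $z_i$ are roots, and each $x^i_j$ is a child of $z_i$. Every
other vertex of $F$ in $\Gamma_0$ keeps its parent, or remains a root. This is
possible because all edges at such a vertex belong to $\Gamma_0$.

The forest $F^+$ has at most $N+\kappa$ roots. Each of its root paths consists
of an initial segment of a root path of $F$, at most one boundary vertex, and
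at most one $z_i$. Apply Proposition \ref{p:surface} to $\Gamma^+_0$ and $F^+$.
Each block then contains $O(\sqrt N)$ boundary vertices.

Remove the $z_i$, and add $B^i_j$ to every block that contained $x^i_j$. A
vertex of $\Gamma_i$ lies in $B^i_j$ for an interval of indices $j$, and the
corresponding $x^i_j$ form a path in $\Gamma_0^+$. So we obtain a
tree-decomposition of $\Gamma$. Each block has gained $O(\sqrt N)$ vertices. We
cover those that lie in $F$ by their own root paths.
\end{proof}

\sus{Hitting the heavy balls}
The next lemma will supply the roots. The existence of the set also follows
from the packing and covering theorem of Bousquet et al.\ \cite{bousquet}. We
need an algorithm, and use the method of Pyrga and Ray \cite{pr}.

\begin{lem}\label{l:net}
Let $G$ be a connected $K_h$-free graph with edge lengths. Let
$\nu:V(G)\to\mathbb Q_{\ge0}$ have total mass at most $1$, and let $M\ge1$. In
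polynomial time we can find a set $D$ of $O(M)$ vertices that meets every ball
$Q$ with $\nu(Q)>1/M$.
\end{lem}

\begin{proof}
We start with an observation. Let $Q_1,\dots,Q_N$ be balls, none contained in
another, with centers $c_i$ and radii $r_i$. Put $g_i(x):=\dist(x,c_i)-r_i$,
and assign each vertex $x$ to the least $i$ that minimizes $g_i(x)$. Then $c_i$
is assigned to $i$, since $g_j(c_i)\le-r_i$ would give $Q_i\subseteq Q_j$. If
$x$ is assigned to $i$, then so is every vertex on a shortest path from $x$ to
$c_i$. Thus the \emph{cells} of this assignment are non-empty and connected.
Their adjacency graph $J$, on the vertex set $\{1,\dots,N\}$, is a minor of
$G$.

First we bound the VC-dimension of the balls, as in \cite{cev,bt}. Suppose that
they shatter a set $X$, and form the cells of the balls of radius zero at the
points of $X$. For distinct $x,y\in X$, take a ball that meets $X$ exactly in
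$\{x,y\}$, and let $v$ be its center. If $z$ is on a shortest path from $v$ to
$x$ or to $y$, then every point of $X$ nearest to $z$ lies in this ball. So the
two paths stay within the cells of $x$ and $y$, and these cells are adjacent.
Hence $J$ is complete and $|X|<h$.

Let $\delta:=1/(2d)$, with $d$ from Lemma \ref{l:facts}(1). There are at most
$|V(G)|^2$ balls. Scan those of mass greater than $1/M$ in order of increasing
mass. Select a ball $Q$ unless $\nu(Q\cap Q')\ge\delta\nu(Q')$ for some ball
$Q'$ selected earlier. The selected balls $Q_1,\dots,Q_N$ satisfy
\[
\nu(Q_i\cap Q_j)<\delta\min\{\nu(Q_i),\nu(Q_j)\}\qquad(i\ne j).
\]
In particular, none contains another. A set system of bounded VC-dimension has
a $\delta$-net of bounded size for every probability measure \cite{hw}. So for
each $i$ there is a set $D_i$ of size $O(1)$ that meets all balls $Q$ with
$\nu(Q\cap Q_i)\ge\delta\nu(Q_i)$. We find it by exhaustive search. The union
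$D$ of the $D_i$ meets every ball of mass greater than $1/M$.

It remains to bound $N$. Form $J$ for the selected balls, and let
$I(x):=\{i\mid x\in Q_i\}$. Let $i\in I(x)$, and let $y$ be a vertex on a
shortest path from $x$ to $c_i$. If $y$ is assigned to $j$, then
\[
g_j(x)\le g_j(y)+\dist(x,y)\le g_i(y)+\dist(x,y)=g_i(x)\le0,
\]
so $j\in I(x)$. Thus $i$ is connected within $J[I(x)]$ to the cell of $x$.
Consequently $J[I(x)]$ has at least $|I(x)|-1$ edges. Multiply by $\nu(x)$, sum
over $x$, and charge each edge of $J$ to its tail in an orientation with
out-degrees at most $d$. This gives
\[
\sum_i\nu(Q_i)\le1+\sum_{ij\in E(J)}\nu(Q_i\cap Q_j)
\le1+d\delta\sum_i\nu(Q_i).
\]
Hence $\sum_i\nu(Q_i)\le2$, and $N\le2M$.
\end{proof}

\section{Graphs with excluded minors}\label{s:minors}
We now pass from the torsos to the whole graph. It matters that the set $A$
below is chosen before the forest.

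\begin{lem}\label{l:paths}
Given a $K_h$-free graph $G$ and a set $U\subseteq V(G)$, we can find in
polynomial time a set $A$ of at most $\kappa$ vertices with the following
property. Suppose that a component $G'$ of $G\setminus A$ contains more than
half of $U$. Then for every spanning rooted forest $F$ of $G'$ with $N$ roots,
we can find in polynomial time $O(\sqrt N)$ root paths whose union halves $U$
in $G'$.
\end{lem}

\begin{proof}
Take the decomposition of Theorem \ref{t:rs} and a block $B$ that halves $U$.
Choose $A\subseteq B$ with $|A|\le\kappa$ such that deleting $A$ from the torso
of $B$ leaves a $\kappa$-almost embeddable graph $\Gamma$. For each component
$K$ of $G\setminus B$, the neighborhood $N(K)$ lies in the intersection of $B$
with an adjacent block. So it is a clique of the torso, of size at most
$\kappa$.

The set $B':=B\cap V(G')$ is non-empty, because $B$ halves $U$. Define a rooted
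forest $F'$ on $B'$ by taking as the parent of $v$ the next vertex of $B'$ on
the root path of $v$ in $F$, if there is one. A vertex and its parent are
adjacent in $G$ or lie in a common set $N(K)$. Hence $F'$ is a forest in
$\Gamma$. A root of $F'$ is a root of $F$, or belongs to $N(K)$ for a component
$K$ that contains a root of $F$. So $F'$ has at most $\kappa N$ roots.

Apply Proposition \ref{p:ae} to $\Gamma$ and $F'$. Attach each vertex of $B'$
to a node whose block contains it. Attach all vertices of each component
$K\subseteq G'$ of $G\setminus B$ to one node whose block contains the clique
$N(K)\setminus A$. Choose a node $\tau$ such that at most $|U|/2$ vertices of
$U$ are attached to each branch of the tree at $\tau$. Let $Y$ be the set of
vertices of $B'$ in the block of $\tau$.

A component $K$ attached to $\tau$ is a component of $G'\setminus Y$, and it
contains at most half of $U$. Every other component of $G'\setminus Y$ is
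attached entirely within one branch. So $Y$ halves $U$ in $G'$. Finally, $Y$ is
covered by $O(\sqrt N)$ root paths of $F'$, and the vertices of each lie on a
root path of $F$.
\end{proof}

The following separator theorem is the heart of the paper. We call the vertices
in $P$ \emph{portals}.

\begin{theo}\label{t:portal}
Let $G$ be $K_h$-free with lengths and weights, let
$\emptyset\ne U\subseteq V(G)$, and let $m\ge1$ be an integer. In polynomial
time we can find sets $P\subseteq R\subseteq V(G)$ with $|P|=O(m)$ such that
\begin{enumerate}
\item $R$ halves $U$, and $R\setminus P$ contains at most half of $U$;
\item $\displaystyle\sum_{uv\in\partial R,\ u\in R}w(uv)\,\dist_{G[R]}(u,P)
\le\vol(G)/m$.
\end{enumerate}
\end{theo}

\begin{proof}
Take $A$ from Lemma \ref{l:paths}. If $A$ halves $U$, put $P:=R:=A$. Otherwise
let $G'$ be the component of $G\setminus A$ that contains more than half of
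$U$. In this proof $\dist$ denotes distance in $G'$. For $x\in V(G')$ let
\[
\nu(x):=\frac{|\{x\}\cap U|}{2|U|}
+\sum_{e\ni x}\frac{w(e)\ell(e)}{4\vol(G)}.
\]
The total mass is greater than $1/4$ and at most $1$.

Apply Lemma \ref{l:net} to $G'$ with an integer $M\ge4$, to be fixed shortly.
The set $D$ is non-empty, since $V(G')$ is a ball. Let $r(x):=\dist(x,D)$, and
let $F$ be a shortest-path forest of $G'$ with root set $D$. Lemma
\ref{l:paths} yields vertices $v_1,\dots,v_p$ whose root paths together halve
$U$ in $G'$. Here $p\le c\sqrt M$ for an integer $c=c(h)\ge1$. We take
$M:=(8cm)^2$, so that $p=O(m)$. Let $Y$ be the union of the $p$ paths, and put
$P:=A\cup(Y\cap D)$.

Each set $\{x\mid\dist(x,v_j)<r(v_j)\}$ is empty or a ball, and it avoids $D$.
So the union $\Omega$ of these sets satisfies
\begin{equation}\label{e:omega}
\nu(\Omega)\le p/M\le1/(8m).
\end{equation}
If $y$ is on the root path of $v_j$, then $\dist(y,v_j)=r(v_j)-r(y)$. Therefore
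\begin{equation}\label{e:wedge}
y\in Y\text{ and }\dist(x,y)<r(y)\quad\Longrightarrow\quad x\in\Omega.
\end{equation}

We thicken $Y$ in proportion to the distance from $D$. For $x\in V(G')$ and
$0\le\theta<1$ let
\[
\varphi(x):=\min_{y\in Y\setminus D}\frac{\dist(x,y)}{r(y)},\qquad
R_\theta:=P\cup\{x\mid\varphi(x)\le\theta\},
\]
where $\min\emptyset=\infty$. Then $R_\theta\supseteq A\cup Y$, so $R_\theta$
halves $U$. By \eqref{e:wedge} we have $R_\theta\setminus P\subseteq\Omega$,
and by \eqref{e:omega} this set contains at most $|U|/4$ elements of $U$. So
(1) holds for every $\theta$.

For $u\in\Omega$ fix a vertex $y_u$ that attains the minimum in $\varphi(u)$.
Suppose that $u\in R_\theta\setminus P$. A shortest path from $u$ to $y_u$ lies
in $R_\theta$, and so does the root path of $y_u$. Hence
$\dist_{G[R_\theta]}(u,P)\le2r(y_u)$. If moreover $e=uv$ is an edge with
$v\notin R_\theta$, then $v\in V(G')$ because $A\subseteq R_\theta$, and
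\[
\varphi(u)\le\theta<\varphi(v)\le\varphi(u)+\ell(e)/r(y_u).
\]
For $\theta$ uniform in $[0,1)$, this has probability at most $\ell(e)/r(y_u)$.
Vertices $u\in P$ contribute nothing to the sum in (2). So the expectation of
this sum is at most
\[
\sum_{u\in\Omega}\sum_{e\ni u}2w(e)\ell(e)\le8\vol(G)\,\nu(\Omega)
\le\vol(G)/m.
\]
We find a good $\theta$ by trying $0$ and the values of $\varphi$ below $1$.
\end{proof}

\sus{Sliding edges}
We shall transform $G$ into a graph $H$ on the same vertices. Each edge $f$ of
$H$ comes with a walk $\alpha(f)$ in $G$ between the ends of $f$. Each edge $e$
of $G$ comes with a walk $\beta(e)$ in $H$ between the ends of $e$. We extend
$\alpha$ to walks by concatenation. Initially $H=G$, and both maps are the
identity.

\begin{defn}
Let $f=uv$ be an edge of $H$, and let $Q$ be a path in $H\setminus\{v\}$ from
$u$ to a vertex $p$. To \emph{slide} $f$ along $Q$, replace it by an edge
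$f'=pv$ with $\alpha(f'):=\alpha(Q)^{-1}\alpha(f)$. In all walks $\beta(e)$,
replace each traversal of $f$ by one of $Qf'$ in the same direction. The result
$(H,\alpha,\beta)$ of a sequence of slides is a \emph{rerouting} of $G$.
\end{defn}

Write $W(e):=\alpha(\beta(e))$, and let $T(e,e')$ be the number of times that
$W(e)$ traverses $e'$. A slide only inserts walks of the form
$\alpha(Q)\alpha(Q)^{-1}$ into $W(e)$. So $W(e)$ contains $e$ and has an odd
number of edges.

We give an edge $f$ of $H$ the length $\ell(\alpha(f))$. Its weight is the sum
of $w(e)$ over all traversals of $f$ by the walks $\beta(e)$. Then
\[
\vol(H)=\sum_ew(e)\,\ell(W(e))=\sum_{e,e'}w(e)\,T(e,e')\,\ell(e').
\]
Sliding $f$ along $Q$ increases the volume by twice the weight of $f$ times the
length of $Q$. Our algorithms store a walk only through the number of times it
traverses each edge.

\begin{theo}\label{t:main}
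Let $G$ be a $K_h$-free graph with $n\ge2$ vertices, lengths, and weights. In
time polynomial in the input size and $1/\epsilon$, we can compute a rerouting
$H$ with $\vol(H)\le(1+\epsilon)\vol(G)$, together with a tree-decomposition of
$H$ of width $O(\epsilon^{-1}\log n)$.
\end{theo}

\begin{proof}
Let $\rho:=2\lfloor\log n\rfloor+2$ and $m:=\lceil4\rho/\epsilon\rceil$. Let
$s=O(m)$ be the bound on $|P|$ in Theorem \ref{t:portal}. We work in rounds and
maintain a family of \emph{pieces} $(C,S)$. Here $C$ is a $K_h$-free subgraph of
the current rerouting, and $S\subseteq V(C)$ has at most $4s$ elements. The
vertices in $V(C)\setminus S$ are \emph{inner}. The pieces partition the edges,
and no two share an inner vertex. We start with the single piece
$(G,\emptyset)$.

A piece without inner vertices is finished. It becomes a leaf of the
decomposition, with block $S$. In each round, every other piece is split as
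follows. Put $U:=V(C)\setminus S$ if $|S|\le3s$, and $U:=S$ otherwise. Apply
Theorem \ref{t:portal} to $C$, with its current lengths and weights. Fix a
shortest-path forest in $C[R]$ with root set $P$. Slide each edge $uv$ of $C$
with $u\in R$ and $v\notin R$ along the root path of $u$. Afterwards all edges
of $C$ that leave $R$ do so at portals. The piece receives the block $S\cup P$
and the following children:
\begin{itemize}
\item[--] the graph $C[R]$, with the set $(S\cap R)\cup P$;
\item[--] for each component $K$ of $C\setminus R$, the graph formed by $K$, its
set of neighbors $P_K\subseteq P$, and all edges of $C$ with an end in $K$,
with the set $(S\cap V(K))\cup P_K$.
\end{itemize}
The first graph is a subgraph of the old $C$. The others are minors of the old
$C$, as we see by contracting the trees of the forest. So all children are
$K_h$-free.

Suppose that $|S|\le3s$. By Theorem \ref{t:portal}(1), each child has at most
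half as many inner vertices as its parent, and its set has at most $4s$
elements. Suppose that $|S|>3s$. Then the set of each child has at most
$|S|/2+s\le3s$ elements, and no new inner vertices arise. Thus any two
consecutive rounds halve the number of inner vertices of a piece, and all
pieces are finished after $\rho$ rounds. In each round at most $n$ pieces are
split.

A child meets its siblings and the block of its parent only within its own set.
This set lies both in the block of the parent and in the block of the child.
Every edge of the final graph $H$ belongs to a finished piece. Hence the blocks
form a tree-decomposition of $H$, and each has at most $5s$ vertices.

The paths along which we slide consist of edges that are not slid in the same
round. So, by Theorem \ref{t:portal}(2), splitting $C$ adds at most
$2\vol(C)/m$ to the volume. As the pieces are edge-disjoint,
\[
\vol(H)\le(1+2/m)^\rho\vol(G)\le e^{\epsilon/2}\vol(G)\le(1+\epsilon)\vol(G).
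\]
Finally, the number of edges in a walk $\alpha(f)$ or $\beta(e)$ grows by a
factor of at most $n$ per round. All traversal counts therefore have
$O(\log^2n)$ bits.
\end{proof}

Theorem \ref{t:main} controls a weighted sum. The usual duality
\cite{raecke,af} turns this into control of every single edge.

\begin{cor}\label{c:dist}
For $G$ as in Theorem \ref{t:main}, and for either of the following conditions,
we can compute in polynomial time an explicit probability distribution that
satisfies it. The distribution is supported on reroutings that come with
tree-decompositions of width $O(\epsilon^{-1}\log n)$.
\begin{enumerate}
\item $\mathbb E\,\ell(W(e))\le(1+\epsilon)\ell(e)$ for every edge $e$.
\item $\mathbb E\sum_ew(e)T(e,e')\le(1+\epsilon)w(e')$ for every edge $e'$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $E:=E(G)$ is non-empty. Both conditions have the form
$\mathbb E\,L\le(1+\epsilon)b$ for a fixed positive vector $b\in\mathbb Q^E$
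and a positive vector $L$ that depends on the rerouting. Put
$\eta:=\epsilon/5$. For any positive $y\in\mathbb Q^E$, Theorem \ref{t:main}
yields a rerouting with $y\cdot L\le(1+\eta)\,y\cdot b$. We use $y$ as the
weights in case (1), and as the lengths in case (2).

We follow Garg and K\"onemann \cite{gk}. Start with $y_e:=1/b_e$ and $z_e:=0$.
In each step, compute a rerouting for the current $y$, and give it the
coefficient $\lambda:=\eta/\max_e(L_e/b_e)$. Multiply each $y_e$ by
$1+\lambda L_e/b_e$, and add $\lambda L_e/b_e$ to $z_e$. Stop when
$z:=\max_ez_e$ reaches $2\eta^{-1}\lceil\log(2|E|)\rceil$. Each step raises
some $z_e$ by $\eta$, so there are polynomially many steps. Each step lengthens
the encoding of $y$ by a polynomial amount that does not depend on $y$.

Let $\Lambda$ be the sum of the coefficients. A step multiplies $y\cdot b$ by
at most $1+(1+\eta)\lambda$, and $\ln(1+x)\ge x/(1+\eta)$ for $0\le x\le\eta$.
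So at the end
\[
\exp\big(z/(1+\eta)\big)\le y\cdot b\le|E|\exp\big((1+\eta)\Lambda\big).
\]
It follows that $z\le\eta z+(1+\eta)^2\Lambda$. Choose each rerouting with
probability $\lambda/\Lambda$. Then
$\mathbb E\,L_e/b_e=z_e/\Lambda\le(1+\eta)^2/(1-\eta)\le1+\epsilon$.
\end{proof}

\section{Approximation algorithms}\label{s:approx}
\sus{Cuts in reroutings}
Inputs are graphs with non-negative edge weights. Edges of weight zero can be
deleted. For a labeling $x$ of the vertices and a rerouting $H$, let
$\cut_H(x)$ be the total weight of the edges of $H$ whose ends have different
labels. If the labels are $0$ and $1$, let $\uncut_H(x)$ be the total weight of
the edges $f=uv$ for which $x(u)+x(v)$ and the number of edges of $\alpha(f)$
have different parity. For $H=G$ these are the edges with $x(u)=x(v)$.

\begin{lem}\label{l:cuts}
Given a weighted $K_h$-free graph $G$, we can compute in polynomial time a list
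of reroutings, with tree-decompositions of width $O(\epsilon^{-1}\log n)$, such
that for every labeling $x$:
\begin{enumerate}
\item $\cut_G(x)\le\cut_H(x)$ for all $H$ in the list;
\item $\cut_H(x)\le(1+\epsilon)\cut_G(x)$ for some $H$ in the list.
\end{enumerate}
The same holds with $\uncut$ in place of $\cut$.
\end{lem}

\begin{proof}
Take the support of the distribution in Corollary \ref{c:dist}(2). Call an edge
\emph{bad} if it is counted by the objective. If $e$ is bad in $G$, then
$\beta(e)$ contains a bad edge of $H$. For $\uncut$, this uses that $W(e)$ has
an odd number of edges. If $f$ is bad in $H$, then $\alpha(f)$ contains a bad
edge of $G$. Hence
\[
\cut_G(x)\le\cut_H(x)\le\sum_{e'\text{ bad}}\ \sum_ew(e)T(e,e'),
\]
and likewise for $\uncut$. Now take expectations.
\end{proof}

\sus{Minimum bisection}
\bis\ asks for a labeling by $0$ and $1$, with exactly $\lfloor n/2\rfloor$
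zeros, that minimizes $\cut_G$.

\begin{theo}\label{t:bis}
On $K_h$-free graphs, \bis\ can be approximated within a factor $1+\epsilon$ in
time $n^{O(1/\epsilon)}$ times a polynomial in the input size.
\end{theo}

\begin{proof}
On a tree-decomposition of width $t$, dynamic programming solves the problem
exactly with tables of size $2^{t+1}(n+1)$. An entry is indexed by the labels
in the current block and by the number of zeros below it. Do this for each $H$
from Lemma \ref{l:cuts}, and return the labeling that is best for $G$. All
these graphs have the same vertex set, so the same labelings are feasible. The
two inequalities of the lemma give the ratio.
\end{proof}

\sus{Minimum uncut}
\unc\ asks for a labeling by $0$ and $1$ that minimizes $\uncut_G$.
Equivalently, it asks for a lightest set of edges whose deletion makes $G$
bipartite.

\begin{theo}\label{t:unc}
On $K_h$-free graphs, \unc\ can be approximated within a factor $1+\epsilon$ in
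time $n^{O(1/\epsilon)}$ times a polynomial in the input size.
\end{theo}

\begin{proof}
Argue as for Theorem \ref{t:bis}, using $\uncut_H$ and omitting the counter.
\end{proof}

\sus{Multiway cut}
In \mwc\ we are given distinct \emph{terminals} $a_1,\dots,a_k$, and we seek a
lightest set of edges whose deletion separates every two of them. Equivalently,
we minimize $\cut_G(x)$ over the labelings with values in $[k]:=\{1,\dots,k\}$
and $x(a_i)=i$.

If $k$ is unbounded, the direct dynamic program is too slow on graphs of
logarithmic tree-width. The next lemma reduces the number of labels to a
constant, and it holds for all graphs. It uses the relaxation of C\u alinescu,
Karloff, and Rabani \cite{ckr} in the round-or-cut manner of Carr et al.\
\cite{carr}.

\begin{lem}\label{l:mwc}
Given a weighted graph $H$ with a tree-decomposition of width $t\ge1$, \mwc\
can be approximated within a factor $1+\epsilon$ in time $2^{O(t/\epsilon)}$
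times a polynomial in the input size and $1/\epsilon$.
\end{lem}

\begin{proof}
We may assume that the optimum is positive. Let $\eta:=\epsilon/3$ and
$q:=2^{\lceil6/\eta\rceil}$, so that $\ln q\ge4/\eta$. Let $\mathcal K$ be the
polytope of non-negative vectors $(x_{v,i})_{v\in V(H),\,i\in[k]}$ with
$\sum_ix_{v,i}=1$ for all $v$ and $x_{a_i,i}=1$ for all $i$. Put
\[
f(x):=\tfrac12\sum_{uv\in E(H)}w(uv)\sum_i|x_{u,i}-x_{v,i}|.
\]
The integer points of $\mathcal K$ are the feasible labelings, and on them $f$
equals $\cut_H$. For $z>0$, let $\mathcal P_z$ be the convex hull of the
integer points $y\in\mathcal K$ with $f(y)\le z$.

We describe a procedure that, given a rational vector $x$, either finds a
multiway cut of weight at most $(1+\eta)z$ or separates $x$ from $\mathcal P_z$
by a linear inequality. If $x\notin\mathcal K$ or $f(x)>z$, such an inequality
is immediate, because $f$ is a maximum of linear functions. So suppose that
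$x\in\mathcal K$ and $f(x)\le z$.

\medskip
In the first step we surround the terminals by sets. For $1/q\le\theta<1$ let
$Y_i:=\{v\mid x_{v,i}>\theta\}$. This set contains $a_i$ and no other terminal.
Draw $\theta$ with density $1/(\theta\ln q)$. An edge $uv$ belongs to
$\partial Y_i$ only for $\theta$ in an interval of length $|x_{u,i}-x_{v,i}|$.
Hence
\[
\mathbb E\Big[\theta\sum_iw(\partial Y_i)\Big]\le\frac{2f(x)}{\ln q}
\le\frac{\eta z}2.
\]
Fix a $\theta$ with $\theta\sum_iw(\partial Y_i)\le\eta z/2$. It suffices to
try $1/q$ and the coordinates of $x$ in $[1/q,1)$. For $v\notin Y_i$, let
$b_i(v)$ be the total weight of the edges from $v$ to $Y_i$. For $v\in Y_i$,
let $b_i(v):=0$.

\medskip
In the second step we give the terminals colors $c:[k]\to[q]$. Consider the
linear function
\[
\Pi(y):=\sum_v\sum_ib_i(v)\sum_{j:\,c(j)=c(i)}y_{v,j}.
\]
For a uniformly random $c$ we have
\[
\mathbb E\,\Pi(x)\le\sum_v\sum_ib_i(v)\,(x_{v,i}+1/q)
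\le2\theta\sum_iw(\partial Y_i)\le\eta z,
\]
since $b_i(v)>0$ implies $x_{v,i}\le\theta$. By the method of conditional
expectations we find a $c$ with $\Pi(x)\le\eta z$.

\medskip
In the third step we use dynamic programming, with tables of size $q^{t+1}$, to
minimize
\[
\Psi(\chi):=\cut_H(\chi)+\sum_v\ \sum_{i:\,c(i)=\chi(v)}b_i(v)
\]
over all $\chi:V(H)\to[q]$ with $\chi(a_i)=c(i)$ for all $i$. Let $\chi$ be
optimal. Delete the edges whose ends have different colors. For each $i$, also
delete the edges from $Y_i$ to vertices of color $c(i)$ outside $Y_i$. The
deleted weight is at most $\Psi(\chi)$. A remaining path that starts at $a_i$
has color $c(i)$ throughout, so it cannot leave $Y_i$. Thus we have a multiway
cut. If $\Psi(\chi)\le(1+\eta)z$, we return it.

Otherwise, let $y$ be any integer point of $\mathcal K$ with $f(y)\le z$.
Composing its labeling with $c$ gives a coloring whose $\Psi$-value is at most
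$f(y)+\Pi(y)$. Therefore $\Pi(y)>\eta z\ge\Pi(x)$, and $\Pi$ separates $x$ from
$\mathcal P_z$. The coefficients of all our inequalities have polynomial size,
independently of $x$.

\medskip
The ellipsoid method decides in polynomial time whether a polytope with
$0/1$-vertices is empty, given a separation oracle
\cite[Theorem~6.4.1]{gls}. We run it with our procedure as the oracle, and stop
as soon as a cut is returned. Until then, all answers are correct both for
$\mathcal P_z$ and for the empty polytope. So if $\mathcal P_z$ is non-empty,
the run cannot finish without a cut being returned.

We try all $z=w_{\min}(1+\eta)^j$ up to the first value that exceeds the total
weight, where $w_{\min}$ is the least positive weight. The best cut found is
within a factor $(1+\eta)^2\le1+\epsilon$ of the optimum.
\end{proof}

\begin{theo}\label{t:mwc}
On $K_h$-free graphs, \mwc\ with any number of terminals can be approximated
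within a factor $1+\epsilon$ in time $n^{O(1/\epsilon^2)}$ times a polynomial
in the input size.
\end{theo}

\begin{proof}
Use Lemmas \ref{l:cuts} and \ref{l:mwc}, each with $\epsilon/3$. For each
rerouting $H$, turn the multiway cut into a labeling: the component of $a_i$
gets label $i$, and components without a terminal get label $1$. Return the
labeling that is best for $G$. Its cost is at most $(1+\epsilon/3)^2$ times the
optimum.
\end{proof}

\section{Other applications of Theorem \ref{t:main}}\label{s:other}
\sus{Stochastic embeddings}
\begin{theo}\label{t:emb}
Let $G$ be a connected $K_h$-free graph with $n\ge2$ vertices and edge lengths.
In polynomial time we can compute a distribution over graphs $H$ with edge
lengths, on the vertex set $V(G)$ and of tree-width $O(\epsilon^{-1}\log n)$,
such that for all vertices $u,v$,
\[
\dist_G(u,v)\le\dist_H(u,v)\ \text{ for every }H,\qquad
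\mathbb E\,\dist_H(u,v)\le(1+\epsilon)\dist_G(u,v).
\]
\end{theo}

\begin{proof}
Use Corollary \ref{c:dist}(1). The map $\alpha$ sends walks of $H$ to walks of
$G$ of the same length, which gives the first inequality. For the second,
concatenate the walks $\beta(e)$ along a shortest path of $G$.
\end{proof}

The dependence on $n$ is optimal. Carroll and Goel \cite{cg} showed that
constant distortion requires tree-width $\Omega(\log n)$ already for planar
graphs.

\sus{Trees on $k$ vertices}
The $k$-MST problem asks for a shortest tree with at least $k$ vertices in a
connected graph with edge lengths.

\begin{cor}
The $k$-MST problem has a PTAS on $K_h$-free graphs.
\end{cor}

\begin{proof}
Bodlaender et al.\ \cite{bckn} solve weighted Steiner tree on graphs of
tree-width $t$ with tables of size $2^{O(t)}$. Keeping one such table for each
number of vertices used solves $k$-MST in time $2^{O(t)}$ times a polynomial.
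Apply this to each rerouting from Corollary \ref{c:dist}(1). The walks
$\beta(e)$ for the edges of an optimal tree show that the optimum of $H$ is, in
expectation, at most $1+\epsilon$ times that of $G$. Conversely, $\alpha$ maps
a tree of $H$ to a connected subgraph of $G$ that contains its vertices and is
no longer.
\end{proof}

\section{Further research}
The exponents of our running times grow with $1/\epsilon$. By the lower bound
of \cite{cg}, this cannot be avoided merely by improving the dependence on $n$
in Theorem \ref{t:emb}. We do not know whether the three cut problems have
schemes with an exponent independent of $\epsilon$.

Theorem \ref{t:rs} enters only through Lemma \ref{l:paths}. A direct proof of
that lemma, or of Theorem \ref{t:portal}, might give reasonable bounds in terms
of $h$.

Finally, all our weights are on edges. A version of Theorem \ref{t:main} for
vertex weights would be the natural route to the corresponding vertex deletion
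problems.

\end{document}
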